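# Global dynamics and stability of large solutions to the 3D Navier–Stokes–Fourier equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study large strong solutions of the heat-conducting compressible Navier–Stokes equations on $\mathbb T^3$, with constant transport coefficients and pressure $R\rho\theta+P(\rho)$. The results are as follows.

- If $P$ is stiff at high density, for instance $P=a\rho^\gamma$ with $\gamma$ large, then no singularity forms after a time $T_*$ that depends only on the mass, energy and entropy of the data. Every solution that reaches $T_*$ is global, stays bounded in $H^2$ and converges exponentially to equilibrium. No a priori bound is assumed.
- For the ideal gas, $P=0$, the same holds under an upper bound for the density on $[0,T_*]$ alone. No bound on the temperature is assumed.
- These global solutions form an open set, and they are stable uniformly in time with a Hölder modulus.

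## 1. Introduction

We consider a viscous heat-conducting gas on $\mathbb T^3=\mathbb R^3/\mathbb Z^3$:

$$
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho u)=0,\\
\rho\dot u+\nabla p=\operatorname{div}\mathbb S(u),\qquad p=R\rho\theta+P(\rho),\\
\rho\dot\theta+R\rho\theta\operatorname{div}u=\kappa\Delta\theta+Q .
\end{cases}\tag{NSF}
$$

The unknowns $U=(\rho,u,\theta)$ are the density, velocity and temperature, and $\dot f=D_tf=f_t+u\cdot\nabla f$. With $\mathbb Du$ the symmetric gradient, $\mathbb S(u)=2\mu\mathbb Du+\lambda\operatorname{div}u\,\mathrm{Id}$ and $Q=\mathbb S(u):\nabla u$. The coefficients are constants with

$$R>0,\qquad\kappa>0,\qquad\mu>0,\qquad 2\mu+3\lambda>0,$$

so that $Q\ge c|\mathbb Du|^2$. We write $\nu=2\mu+\lambda$.

### 1.1. Short review of the system (NSF)

#### 1.1.1. Well-posedness and blow-up criteria

Strong solutions exist locally in time [17]. They are global near equilibrium [13], and for data of small energy under additional bounds [8, 9]. Large weak solutions exist when the heat conductivity grows with the temperature and the pressure has a cold part $P$ [2].

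Continuation criteria for the ideal gas in terms of the density and the temperature were proved in [4, 16, 19]. For the barotropic equations, singularities do occur [15].

#### 1.1.2. Global dynamics and stability

For the incompressible equations, every global strong solution tends to zero and is stable [5, 10]. For compressible flows, Villani [18] proved convergence to equilibrium assuming that the solution is smooth uniformly in time.

He, Huang and Wang [6] proved decay and stability for barotropic flows in $\mathbb R^3$ under the hypotheses $\sup_t\|\rho\|_{C^\alpha}<\infty$ and $\lambda<2\mu$. On the torus and in domains with slip, convergence of barotropic flows follows from a uniform upper bound on the density [12, 20].

For the ideal heat-conducting gas, Zhang and Zi [21] proved exponential convergence on $\mathbb T^3$, assuming uniform positive upper and lower bounds on both $\rho$ and $\theta$. He, Huang and Wang [7] treated $\mathbb R^3$, assuming that $\rho$ is bounded in $C^\alpha$ and $\theta$ in $L^\infty$.

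Weak solutions with growing conductivity converge in Lebesgue norms [3]. This does not exclude concentration on small sets as $t\to\infty$, and it gives no stability of smooth solutions.

The question addressed here is whether the uniform bounds assumed in [7, 18, 21] can be proved.

### 1.2. Main idea and strategy

The arguments of [6, 10] start from $\int_0^\infty\|\nabla u\|_{L^2}^2dt<\infty$. For (NSF) this bound is not available, because heat can be turned back into work. What is integrable is the entropy production

$$
D(t)=\int\Big(\frac Q\theta+\kappa\frac{|\nabla\theta|^2}{\theta^2}\Big)dx .
$$

A hot spot of radius $r$, velocity $r^{-1}$ and temperature $r^{-2}$ has $\|\nabla u\|_{L^2}^2\sim r^{-1}$, but contributes only $r$ to $D$. Thus $D$ is supercritical, even when the density is bounded.

We use the fact that heat leaving a hot spot has to cross every lower temperature level. The proof has three steps.

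1. *Ascent.* Starting from a time interval on which $\int D$ is small, we construct nested intervals $I_n$ and levels $k_n\to\infty$. On $I_n$, the mean heat flux across the level $k_n$ is at most a tiny power of $k_n$.
2. *Descent.* A strong solution is bounded by a fixed power of $k_n$ for some large $n$, over which we have no control. We show that such a bound at one time of $I_{n+1}$ implies the better bound, with $k_n$ in place of $k_{n+1}$, at one time of $I_n$. Downward induction then gives a universal bound.
3. *Convergence.* The universal bound yields an entropy–entropy production inequality, and then control of the $H^2$ norm.

Truncating the temperature is an idea in the tradition of De Giorgi and of Boccardo and Gallouët [1]; see [2, 14] for (NSF). The effective flux and material derivative estimates are those of Hoff [8] and Huang and Li [9]. The pressure identity is that of Lions [11]. The new ingredient is the combination of steps 1 and 2.

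### 1.3. Notation and main results

We write $\|\cdot\|_q$ for the $L^q(\mathbb T^3)$ norm and $\langle f\rangle_I$ for the average of $f$ over a time interval $I$.

The function $P\in C^\infty(0,\rho_*)$, with $0<\rho_*\le\infty$, is nonnegative and convex, and $P=O(\rho^2)$ as $\rho\to0$. Let $\gamma_0\ge2000$ be the absolute constant fixed in Section 2.3. We consider two cases.

**Stiff gas.** $P\to\infty$ as $\rho\to\rho_*$, and for some $\varepsilon\in[0,\frac1{100}]$,

$$
C^{-1}P^{1+\varepsilon}-C\le\rho P'\le C(1+P)^{1+\varepsilon},\qquad \rho^{\gamma_0}\le C(1+P).\tag{1.1}
$$

Examples are $a\rho^\gamma$ with $\gamma\ge\gamma_0$, and the close-packing laws $a\rho^2(\rho_*-\rho)^{-\beta}$ with $\beta\ge100$, for any $a>0$. Both can be modified so that $P$ vanishes below any prescribed density $\rho_1<\rho_*$. The gas is then exactly ideal for $\rho\le\rho_1$, at all temperatures.

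**Ideal gas.** $P\equiv0$ and $\rho_*=\infty$. We then put $\varepsilon=0$.

A datum $U_0\in H^2$ is *admissible* if $0<\rho_0<\rho_*$ and $\theta_0>0$. It generates a maximal strong solution on an interval $[0,T^*)$; see Lemma 5.1. Set $H(\rho)=\rho\int_0^\rho P(z)z^{-2}dz$ and

$$
E=\int\Big(\tfrac12\rho|u|^2+\rho\theta+H(\rho)\Big),\qquad \mathcal S=\int\rho(\log\theta-R\log\rho).
$$

Let $U_\infty=(\rho_\infty,u_\infty,\theta_\infty)$ be the constant state with the same mass, momentum and energy as $U_0$, and let $p_\infty$ be its pressure. The size of the data is measured only by a number $K\ge1$ such that

$$
K^{-1}\le\int\rho_0\le K,\qquad E(0)\le K,\qquad \mathcal S(0)\ge-K.\tag{1.2}
$$

**Theorem 1.1.** *For every $K$ there are $T_*$ and $C$, depending only on $K$ and the equations, with the following property. Let $U_0$ be admissible and satisfy (1.2), and suppose that $T^*>T_*$. For the ideal gas, suppose also that $\rho\le K$ on $[0,T_*]\times\mathbb T^3$. Then:*

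1. **(No late singularity)** *$T^*=\infty$.*
2. **(Universal bounds)** *For all $t\ge T_*$,*
$$\|\rho(t)\|_\infty+\|P(\rho(t))\|_\infty+\|(u,\theta)(t)\|_{H^1}\le C.$$
3. **(Regularity and decay)** *$\sup_{t\ge0}\|U(t)\|_{H^2}<\infty$, and $\rho,\theta$ stay bounded away from zero. For $0\le s<2$ there are $C_s,c_s>0$, which may depend on the solution, such that*
$$\|U(t)-U_\infty\|_{H^s}\le C_se^{-c_st}.$$

**Remark 1.1.** For a stiff gas, the lifespan belongs to $(0,T_*]\cup\{\infty\}$, and no solution blows up at infinite time. For the ideal gas, note that (1.2) is preserved by the flow. A global solution therefore either converges exponentially, or its density exceeds every large $K$ in every time window of length $T_*(K)$.

**Theorem 1.2.** *Let $\bar U$ be a global strong solution, with bounded density in the ideal case. For every $\Lambda>0$ there is $d_0>0$ such that any datum with*

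$$\|U_0\|_{H^2}\le\Lambda,\qquad d:=\|U_0-\bar U(0)\|_2\le d_0$$

*generates a global solution with the properties of Theorem 1.1. For $0\le s<2$ there are $C_s,\alpha_s>0$, independent of $U_0$, such that*

$$\sup_{t\ge0}\|U(t)-\bar U(t)\|_{H^s}\le C_sd^{\alpha_s}.$$

*In particular, for a stiff gas the set of all data with a global strong solution is open in $H^2$.*

**Remark 1.2.** We do not remove the density hypothesis for the ideal gas, and we treat neither $\mathbb R^3$ nor zero bulk viscosity. The constant $\gamma_0$ given by the proof is very large, and we have not tried to optimize it.

### 1.4. Organization of the paper

Section 2 derives universal bounds from small entropy production. Section 3 proves Theorem 1.1 and Section 4 proves Theorem 1.2. Standard tools are collected in the appendix.

## 2. Universal bounds from small entropy production

In Sections 2 and 3, $U$ is a strong solution on $[0,T)$ satisfying (1.2), with $\rho\le2K$ in the ideal case. After a Galilean transformation, $\int\rho u=0$.

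Constants $C,c$ depend only on $K$ and the equations. If $\rho\le M$ on the time interval considered, with $M\geq1$, then $C_M$ denotes a constant of the form $CM^N$. Here **the exponent $N$ is absolute**: it depends on none of $P$, $\gamma_0$ and $K$. Likewise $C_{M,L}$ stands for $C(ML)^N$. We fix $\delta=10^{-3}$.

**Lemma 2.1.** *Mass, momentum and energy are conserved, $\mathcal S'=D$, and*

$$
\int_0^TD\,dt\le C,\qquad \int\big(\rho\theta+P^{1-\varepsilon}+\rho^{1001}\big)\le C,\tag{2.1}
$$

$$
\|u\|_6\le C\|\nabla u\|_2,\qquad\|\dot u\|_6\le C\|\nabla\dot u\|_2,\qquad\|\theta\|_6\le C(1+\|\nabla\theta\|_2).\tag{2.2}
$$

*Proof.* The balance laws follow directly from (NSF), and $\mathcal S\le E+R/e$ bounds $\int D$. Where $P\ge1$, (1.1) gives $P(z)/z^2\ge cP'(z)P(z)^{-\varepsilon}/z$. Integrating, we get $P^{1-\varepsilon}\le C(1+H)$, and (2.1) follows. Finally, (2.2) is the Poincaré–Sobolev inequality, since $\|\rho\|_2\le C$, $\int\rho u=\int\rho\dot u=0$ and $\int\rho\theta\le K$. ∎

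### 2.1. The heat flux across high temperature levels

For $k>0$ let $h_k(z)=\min\{1,(2-z/k)_+\}$ and $\phi_k(z)=\int_0^zh_k$. Define

$$
\sigma_k(t)=\int h_k(\theta)Q+\frac\kappa k\int_{\{k<\theta<2k\}}|\nabla\theta|^2,\qquad m_k(t)=\int_{\{\theta>k\}}\rho .
$$

We also put $h_\infty=1$, $\phi_\infty(z)=z$ and $\sigma_\infty=\int Q$. For $k<k'\le\infty$ let

$$
B_{k,k'}=\int\rho\,(\phi_{k'}-\phi_k)(\theta)\ge0,\qquad \mathcal E_{k,k'}=\int_{\{k<\theta<2k'\}}\rho^2\theta^2 .
$$

**Lemma 2.2.** *Let $2K^2\le k<k'\le\infty$. Then*

$$
\sigma_k\le4kD,\qquad m_{2k}^{1/3+\delta}\le C\sigma_k/k,\tag{2.3}
$$

$$
\tfrac12\sigma_{k'}-\sigma_k-C\mathcal E_{k,k'}\le \frac d{dt}B_{k,k'}\le\tfrac32\sigma_{k'}+C\mathcal E_{k,k'}.\tag{2.4}
$$

*If moreover $4k\le k'<\infty$, then*

$$
k'm_{k'}\le2B_{k,k'},\qquad k'B_{k,k'}+\mathcal E_{k,k'}\le C(k')^2m_k^{1-\delta}.\tag{2.5}
$$

*Proof.* By (2.1) and Hölder's inequality, every measurable set $A$ satisfies

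$$
\int_A\rho\le C|A|^{1-\delta},\qquad\int_A\rho^2\le C\Big(\int_A\rho\Big)^{1-\delta}.\tag{2.6}
$$

The first bound in (2.3) is immediate. For the second, the set $\{\theta\le k\}$ carries mass at least $1/(2K)$, so its measure is at least $c$. The function $f=1-h_k(\theta)$ vanishes there. Hence

$$|\{\theta>2k\}|^{1/3}\le\|f\|_6^2\le C\|\nabla f\|_2^2\le C\sigma_k/k,$$

and (2.6) completes the proof of (2.3).

Multiplying the temperature equation by $h_k(\theta)$ gives

$$\frac d{dt}\int\rho\phi_k(\theta)=\sigma_k-R\int h_k(\theta)\rho\theta\operatorname{div}u .$$

Subtract this identity from the one for $k'$. Since $0\le h_{k'}-h_k\le h_{k'}$ and $(\operatorname{div}u)^2\le CQ$, the difference of the two work terms is at most $\frac12\sigma_{k'}+C\mathcal E_{k,k'}$ in absolute value. This proves (2.4).

Finally, $\phi_{k'}-\phi_k$ vanishes below $k$, is at most $\frac32k'$, and is at least $k'/2$ above $k'$. Together with (2.6), this gives (2.5). ∎

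Given $k_0$, define

$$k_{n+1}=k_n^{1+\delta},\qquad \ell_n=k_n^{-0.52},\qquad\Sigma_n=\sum_{j=0}^n(\sigma_{k_j/2}+\sigma_{k_j}).$$

**Proposition 2.1.** *There are $k_0$ and $\eta_0>0$, depending only on $K$ and the equations, with the following property. Let $I_0\subset[0,T)$ be a closed interval with $|I_0|=\ell_0$ and $\int_{I_0}D\le\eta_0$. Then there are closed intervals $I_n$ of length $\ell_n$, with $I_{n+1}$ contained in the second quarter of $I_n$, such that*

$$
\langle\Sigma_n\rangle_{I_n}\le k_n^\delta,\qquad\sup_{I_n}m_{k_n}\le k_n^{-1.51}.\tag{2.7}
$$

*Moreover,*

$$
\Big\langle\int_{\{\theta\le k_n\}}\rho\theta^2\Big\rangle_{I_n}\le Ck_n^\delta.\tag{2.8}
$$

*Proof.* *Step 1: The inductive step.* Assume (2.7) for $n$, and write $k=k_n$, $\ell=\ell_n$. The constants in this step do not depend on $k_0$. Since $1.51(\frac23-2\delta)>1+2\delta$, (2.3) and (2.7) give

$$
k_{n+1}^2m_k^{1-\delta}\le k\,m_k^{1/3+\delta}\le C\sigma_{k/2}\qquad\text{on }I_n.\tag{2.9}
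$$

Let $k'$ be $k_{n+1}/2$ or $k_{n+1}$, and let $B=B_{k,k'}$. For large $k_0$, Lemma 2.2 and (2.9) give, on $I_n$,

$$
\tfrac12\sigma_{k'}-C\Sigma_n\le B'\le\tfrac32\sigma_{k'}+C\Sigma_n,\qquad B\le Ck^{-1}\Sigma_n\le C\ell\,\Sigma_n .
$$

By the last bound, there are $t'$ in the first quarter and $t''$ in the last quarter of $I_n$ at which $B\le C\ell k^\delta$. Integrating the lower bound for $B'$ gives $\int_{t'}^{t''}\sigma_{k'}\le C\ell k^\delta$. The upper bound for $B'$ then gives $B\le C\ell k^\delta$ on $[t',t'']$.

Thus, on the second quarter $J$ of $I_n$,

$$\langle\Sigma_{n+1}\rangle_J\le Ck^\delta,\qquad\sup_Jm_{k_{n+1}}\le C\ell k^\delta/k_{n+1}=Ck^{-1.52}.$$

For large $k_0$, the interval $J$ contains at least $\ell/(8\ell_{n+1})$ non-overlapping intervals of length $\ell_{n+1}$. On one of them, which we call $I_{n+1}$, the average of $\Sigma_{n+1}$ is at most $Ck^\delta$. We fix $k_0$ so large that $Ck^\delta\le k^{\delta(1+\delta)}$ and $Ck^{-1.52}\le k^{-1.51(1+\delta)}$ for all $k\ge k_0$. Then (2.7) holds for $n+1$.

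*Step 2: The case $n=0$.* By (2.3), $\Sigma_0\le6k_0D$ and $m_{k_0/4}^{1-\delta}\le CD$. For $B=B_{k_0/4,k_0}$, Lemma 2.2 therefore gives $B+|B'|\le Ck_0^2D$. Hence $\sup_{I_0}m_{k_0}\le C(k_0)\eta_0$, and (2.7) holds if $\eta_0$ is small.

*Step 3: Proof of (2.8).* The intervals are nested, so (2.9) holds on $I_n$ for every index $j\le n$. Therefore

$$\int_{\{\theta\le k_n\}}\rho\theta^2\le Kk_0+\sum_{j<n}k_{j+1}^2m_{k_j}\le C+C\Sigma_n .$$

Averaging over $I_n$ gives (2.8). ∎

### 2.2. Dissipation inequalities

Let $F=\nu\operatorname{div}u-p$ and $\omega=\operatorname{curl}u$. Then

$$
\rho\dot u=\nabla F-\mu\operatorname{curl}\omega,\qquad\|\nabla F\|_q+\|\nabla\omega\|_q\le C\|\rho\dot u\|_q\quad(q=2,6).\tag{2.10}
$$

For $2\le r\le4$, the continuity equation gives

$$
\frac d{dt}\int P^r=-\int g_r\operatorname{div}u,\qquad g_r=rP^{r-1}\rho P'-P^r.\tag{2.11}
$$

By convexity and (1.1), $0\le g_r\le C(1+P)^{r+\varepsilon}$. There is also $C_1\ge2$ such that $g_r\ge cP^{r+\varepsilon}$ when $P\ge C_1$. Put

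$$V=1+|F|+|\omega|+\sqrt\rho\,\theta,\qquad\Omega_+=\{P>C_1V\},$$

and define

$$
\begin{aligned}
X&=1+\int\big(F^2+|\omega|^2+\rho\theta^2+P^2\big),\\
Y&=X+\|\sqrt\rho\,\dot u\|_2^2+\|\nabla\theta\|_2^2+\int_{\Omega_+}P^{3+\varepsilon},\\
Z&=1+\|\sqrt\rho\,\dot u\|_2^2+\|\nabla\theta\|_2^2+\int P^{3+\varepsilon},\\
w&=1+\|\nabla\dot u\|_2+\|\theta\|_{H^2}.
\end{aligned}
$$

Suppose that $\rho\le M$. On $\Omega_+$ we have $P/2\le\nu\operatorname{div}u\le C_MP$. The div–curl estimate gives $\|\nabla u\|_q\le C_M\|V+P\|_q$ for $2\le q\le6$. With (2.2), (2.10) and interpolation, we obtain

$$
\begin{gathered}
\|V\|_2^2+\|\nabla u\|_2^2\le C_MX,\qquad\|V+\theta\|_6^2\le C_MY,\\
\|V+P\|_3+\|\nabla u\|_3\le C_M\big((XY)^{1/4}+Y^{1/3}\big),\qquad Z\le C_MX^{2/3}Y .
\end{gathered}\tag{2.12}
$$

The last bound uses $P^{3+\varepsilon}\le CV^{10/3}$ outside $\Omega_+$.

**Proposition 2.2.** *On any interval where $\rho\le M$, there is a functional $\widetilde X$ with $cX\le\widetilde X\le C_MX$ and*

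$$
\widetilde X'+cY\le\widetilde X+C_M\|\nabla u\|_2^2\,X^{2.09}.\tag{2.13}
$$

*Proof.* Let $\mathcal N=\int V^{2+\varepsilon}|\nabla u|$.

*Step 1: Estimate of $F$ and $\omega$.* Multiply the identity in (2.10) by $\dot u$ and integrate by parts. We use

$$
\nu\operatorname{div}\dot u=\dot F+\dot p+O(|\nabla u|^2),\qquad\operatorname{curl}\dot u=\dot\omega+O(|\nabla u|^2),
$$

$$
\dot p=R(\kappa\Delta\theta+Q)-\big(R(1+R)\rho\theta+\rho P'\big)\operatorname{div}u .
$$

The term containing $\Delta\theta$ is at most $C\|\nabla F\|_2\|\nabla\theta\|_2$. Hence

$$
\begin{aligned}
&\frac d{dt}\int\Big(\frac{F^2}\nu+\mu|\omega|^2\Big)+\|\sqrt\rho\,\dot u\|_2^2\\
&\qquad\le C_M\Big(\|\nabla\theta\|_2^2+\mathcal N+\int V|\nabla u|^2+\int_{\Omega_+}VP^{1+\varepsilon}|\operatorname{div}u|\Big).
\end{aligned}
$$

By Young's inequality, for $0<\tau<1$ the last integral is at most $C_M\tau\int_{\Omega_+}P^{3+\varepsilon}+C\tau^{-2}\mathcal N$.

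*Step 2: Estimates of $\theta$ and $P$.* Multiply the temperature equation by $\theta$, and use (2.11) with $r=2$. This gives

$$
\frac d{dt}\int\rho\theta^2+2\kappa\|\nabla\theta\|_2^2\le C\int\theta|\nabla u|^2+C\mathcal N,\qquad\frac d{dt}\int P^2+c\int_{\Omega_+}P^{3+\varepsilon}\le C\mathcal N .
$$

*Step 3: Closing the estimate.* Let

$$\widetilde X=1+\int\big(\nu^{-1}F^2+\mu|\omega|^2+A\rho\theta^2+P^2\big).$$

Choose $A$ and $1/\tau$ large, both of the form $C_M$. Adding the inequalities above and $cX\le\widetilde X$, we get

$$\widetilde X'+cY\le\widetilde X+C_M\mathcal N+C_M\int(V+\theta)|\nabla u|^2 .$$

By (2.12),

$$
\mathcal N\le\|\nabla u\|_2\|V\|_{4+2\varepsilon}^{2+\varepsilon}\le C_M\|\nabla u\|_2X^{\frac{1-\varepsilon}4}Y^{\frac{3(1+\varepsilon)}4},
$$

$$
\int(V+\theta)|\nabla u|^2\le\|V+\theta\|_6\|\nabla u\|_2\|\nabla u\|_3\le C_M\|\nabla u\|_2\big(X^{\frac14}Y^{\frac34}+Y^{\frac56}\big).
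$$

Absorb the powers of $Y$ by Young's inequality, and use $\|\nabla u\|_2^2\le C_MX$. The remainder is $C_M\|\nabla u\|_2^2X^{(2+2\varepsilon)/(1-3\varepsilon)}$, and this exponent is less than $2.09$. ∎

The next lemma shows that the flux across one sufficiently high level controls the solution.

**Lemma 2.3.** *Let $J=[t_1,t_2]$ with $|J|\le2$, $\rho\le M$ on $J$, and $X(t_1)\le L$. For $k\ge2K^2$ put*

$$G=\int_J\sigma_k\,dt+Lk^{-1}+L^{5/3}k^{-4/3}.$$

*If $C_MGL^{1.09}\le1$ for a suitable $C_M$, then*

$$
\sup_JX+\int_JY\le C_ML,\qquad\int_J\Big(\|\nabla u\|_2^2+\int_{\{\theta>k\}}\rho\theta^2\Big)dt\le C_MG.\tag{2.14}
$$

*Proof.* Let $\Phi(t)=\sup_{[t_1,t]}X+\int_{t_1}^tY$. By (2.13), there is $A\ge1$ of the form $C_M$ such that

$$\Phi(t)\le AL+A\,\Phi(t)^{2.09}\int_{t_1}^t\|\nabla u\|_2^2 .$$

We also have $B_{k,\infty}\le X/k$ and

$$\int_{\{\theta>k\}}\rho\theta^2\le k^{-4/3}\int\rho\theta^{10/3}\le C_Mk^{-4/3}X^{2/3}Y .$$

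Integrate the first inequality of (2.4) with $k'=\infty$, and use $\int Q\ge\mu\|\nabla u\|_2^2$. As long as $\Phi(t)\le3AL$, this gives the second bound in (2.14) on $[t_1,t]$. Then $\Phi(t)\le AL+C_MGL^{2.09}\le2AL$, and a continuity argument finishes the proof. ∎

**Proposition 2.3.** *Let $J=[t_1,t_2]$ with $|J|\le2$, $\rho\le M$ on $J$, and $\sup_JX+\int_JY\le L$. Then*

$$
\sup_JZ+\int_Jw^2\le C_{M,L}Z(t_1),\tag{2.15}
$$

$$
\|P(t)\|_\infty\le\min\Big\{\|P(t_1)\|_\infty,\frac C{t-t_1}\Big\}+C_{M,L}Z(t_1)^2\qquad(t\in J).\tag{2.16}
$$

*Proof.* In this proof, $\lesssim$ hides a factor $C_{M,L}$. As in (2.12),

$$\|V+\theta\|_6^2\lesssim Z,\qquad\|\nabla u\|_3^2\lesssim Z^{2/3},\qquad\int_JZ\lesssim1 .$$

Consequently

$$\int V^{4+2\varepsilon}+\int\theta^2|\nabla u|^2\lesssim Z^{5/3},\qquad\int\theta Q\lesssim Z^{5/6}.$$

Put $\mathcal W=\int P^{4+2\varepsilon}$.

*Step 1: Estimate of $\dot u$.* Let $\mathbb A=\mathbb S(u)-p\,\mathrm{Id}$. Applying $\partial_t+\operatorname{div}(u\,\cdot)$ to the momentum equation gives

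$$\rho D_t\dot u_i=\partial_j\big(\dot{\mathbb A}_{ij}+\mathbb A_{ij}\operatorname{div}u-\mathbb A_{il}\partial_lu_j\big).$$

Here $D_t\mathbb S(u)=\mathbb S(\dot u)+O(|\nabla u|^2)$ and $\dot p=R\rho\dot\theta-(R\rho\theta+\rho P')\operatorname{div}u$. Testing with $\dot u$, we obtain

$$
\frac d{dt}\|\sqrt\rho\,\dot u\|_2^2+\mu\|\nabla\dot u\|_2^2\lesssim\|\sqrt\rho\,\dot\theta\|_2^2+\mathcal W+Z^{5/3}.
$$

*Step 2: Estimate of $\nabla\theta$.* Test the temperature equation with $\dot\theta$, and write

$$\int Q\dot\theta=\frac d{dt}\int Q\theta-\int\theta(\dot Q+Q\operatorname{div}u).$$

The error terms are handled by the bounds

$$
\begin{gathered}
|\dot Q|\le C\big(|\nabla u||\nabla\dot u|+|\nabla u|^3\big),\qquad\int|\nabla u||\nabla\theta|^2\lesssim Z^{1/4}\|\Delta\theta\|_2^{3/2},\\
\|\Delta\theta\|_2^2\lesssim\|\sqrt\rho\,\dot\theta\|_2^2+\mathcal W+Z^{5/3}.
\end{gathered}
$$

For $0<\tau<1$ we get

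$$
\frac d{dt}\Big(\kappa\|\nabla\theta\|_2^2-2\int\theta Q\Big)+\|\sqrt\rho\,\dot\theta\|_2^2\le\tau\|\nabla\dot u\|_2^2+C_{M,L}\tau^{-1}(\mathcal W+Z^{5/3}).
$$

*Step 3: Closing the estimate.* Since $\nu\operatorname{div}u\ge P-|F|$, (2.11) gives

$$\frac d{dt}\int P^{3+\varepsilon}+c\mathcal W\le C\int V^{4+2\varepsilon}\lesssim Z^{5/3}.$$

Let

$$\widetilde Z=\|\sqrt\rho\,\dot u\|_2^2+A_1\Big(\kappa\|\nabla\theta\|_2^2-2\int\theta Q\Big)+A_2\int P^{3+\varepsilon}+A_3 .$$

Choose $A_1,1/\tau,A_2,A_3$ large, in this order, all of the form $C_{M,L}$. Then

$$Z/2\le\widetilde Z\lesssim Z,\qquad\widetilde Z'+C_{M,L}^{-1}w^2\lesssim Z^{5/3}.$$

It follows that $(\widetilde Z^{1/3})'\lesssim Z$, and so $\sup_JZ\lesssim Z(t_1)$. Integrating the inequality for $\widetilde Z$ gives (2.15).

*Step 4: Pointwise bound for $P$.* By (1.1) and Young's inequality,

$$\dot P\le\nu^{-1}\rho P'(|F|-P)\le-cP^2+C(1+\|F\|_\infty^4).$$

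By (2.2) and (2.10), $\|F\|_\infty^4\le C\|F\|_6^2\|F\|_{W^{1,6}}^2\lesssim Zw^2$. Comparison along particle paths, together with (2.15), gives (2.16). ∎

### 2.3. Descent to a universal bound

**Proposition 2.4.** *There is $\eta>0$, depending only on $K$ and the equations, such that if $2\le t<T$ and $\int_{t-2}^tD\le\eta$, then*

$$
\sup_{[t-1,t]}\big(\|\rho\|_\infty+\|P\|_\infty+X+Z\big)+\int_{t-1}^tw^2\le C.\tag{2.17}
$$

*Proof.* Take $\eta\le\eta_0$, and apply Proposition 2.1 with $I_0\subset[t-2,t-1]$.

When Proposition 2.3 is applied after Lemma 2.3, the last term in (2.16) is at most $C(MLZ(t_1))^{N_0}$, for an absolute $N_0\ge1$. Put $N_1=5N_0+1$ and consider the statement

$$
(\mathrm D_n):\qquad X\le k_n^{0.47},\quad Z\le k_n^2,\quad\|P\|_\infty\le k_n^{N_1}\quad\text{at some time of }I_n .
$$

The solution is strong on the compact interval $I_0$, so $(\mathrm D_n)$ holds for all sufficiently large $n$. We show that $(\mathrm D_{n+1})$ implies $(\mathrm D_n)$ for $n\ge n_1$, where $n_1$ depends only on $K$ and the equations.

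Write $k=k_n$, $\ell=\ell_n$, $I_n=[a,a+\ell]$ and $L=k^{0.471}$. Let $t_1\in I_{n+1}$ be a time given by $(\mathrm D_{n+1})$. Then $t_1\le a+\ell/2$, $X(t_1)\le L$ and $Z(t_1)\le k^3$.

*Step 1: Propagation to the end of $I_n$.* As long as $\|P\|_\infty\le2k_{n+1}^{N_1}$, we have

$$\rho\le M:=Ck^{2N_1/\gamma_0}.$$

This follows from (1.1) for a stiff gas, and from $\rho\le2K$ for the ideal gas. Steps 1–3 involve finitely many constants $C_M$, and their exponents are bounded by an absolute $N_2\ge1$. We fix $\gamma_0=4N_1N_2/\delta$. For large $n_1$, both $M$ and all these constants are then at most $k^\delta$.

By (2.7), the quantity $G$ of Lemma 2.3 satisfies

$$G\le k^{-0.519}+k^{-0.529}+k^{-0.548}\le3\ell k^\delta .$$

Also $L^{1.09}\le k^{0.514}$. So Lemma 2.3 and Proposition 2.3 apply, and

$$
\|P(t')\|_\infty\le\min\Big\{k_{n+1}^{N_1},\frac C{t'-t_1}\Big\}+Ck^{N_1-1}.\tag{2.18}
$$

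The right-hand side is less than $2k_{n+1}^{N_1}$. By continuity, (2.14) and (2.18) hold on all of $[t_1,a+\ell]$.

By (2.14), we can choose $t_-\in[a+\frac58\ell,a+\frac34\ell]$ and $t_+\in[a+\frac78\ell,a+\ell]$ with $\|\nabla u(t_\pm)\|_2^2\le C_Mk^\delta$. Let $I=[t_-,t_+]$. From (2.8) and (2.14),

$$
\sup_IX\le C_ML,\qquad\langle Y\rangle_I\le C_Mk,\qquad\Big\langle\|\nabla u\|_2^2+\int\rho\theta^2\Big\rangle_I\le C_Mk^\delta.\tag{2.19}
$$

To improve the bound on $X$, it remains to estimate $\|P\|_2$.

*Step 2: The time average of the pressure.* Interpolating between $\int P^{1-\varepsilon}$ and $\int P^2$, we get $\|p\|_1\le CX^\varepsilon\le C_Mk^{0.005}$ on $I$.

Let $\psi=\Delta^{-1}\operatorname{div}(\rho u)$. The momentum equation gives

$$p=-\partial_t\psi+\int p+\nu\operatorname{div}u-\Delta^{-1}\operatorname{div}\operatorname{div}(\rho u\otimes u).$$

Put $f=-\langle\partial_t\psi\rangle_I$, which has zero spatial mean. Since $\|\rho u\otimes u\|_2\le C_M\|\nabla u\|_2^2$, (2.19) implies

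$$\|\langle p\rangle_I-f\|_2+\|f\|_1\le C_Mk^{0.005}.$$

By the choice of $t_\pm$,

$$\|\nabla f\|_6\le C\ell^{-1}\max_\pm\|\rho u(t_\pm)\|_6\le C_Mk^{0.521}.$$

Now $\|f\|_2\le C\|f\|_1^{4/7}\|\nabla f\|_6^{3/7}$, and $\frac87(0.005)+\frac67(0.521)<0.46$. Since $0\le P\le p$, we conclude that

$$
\|\langle P\rangle_I\|_2^2\le C_Mk^{0.46}.\tag{2.20}
$$

*Step 3: The fluctuation of the pressure.* Let $\Pi$ be the Fourier projection onto $|\xi|\le k^{0.3}$. For the high frequencies, write $P=\nu\operatorname{div}u-R\rho\theta-F$. By (2.10) and (2.19),

$$
\big\langle\|(1-\Pi)P\|_2^2\big\rangle_I\le C_M\big(k^\delta+k^{-0.6}\langle Y\rangle_I\big)\le C_Mk^{0.4}.\tag{2.21}
$$

For the low frequencies, use

$$\partial_tP=-\operatorname{div}(Pu)+(P-\rho P')\operatorname{div}u .$$

By (2.12),

$$\|(1+P)^{1+\varepsilon}\|_2\le\|1+P\|_2^{1-2\varepsilon}\|1+P\|_3^{3\varepsilon}\le C_MX^{1/2}Y^{3\varepsilon/2}.$$

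Bernstein's inequality therefore gives

$$
\begin{aligned}
\|\partial_t\Pi P\|_2&\le Ck^{0.45}\big(\|Pu\|_{3/2}+\|(1+P)^{1+\varepsilon}\operatorname{div}u\|_1\big)\\
&\le C_Mk^{0.45}\|\nabla u\|_2X^{1/2}Y^{3\varepsilon/2}.
\end{aligned}
$$

Integrating over $I$ and using (2.19), we obtain

$$
\sup_I\|\Pi(P-\langle P\rangle_I)\|_2\le C_Mk^{0.45}\,\ell\,k^{\delta/2}L^{1/2}k^{0.015}\le C_Mk^{0.2}.\tag{2.22}
$$

From (2.19)–(2.22), $\langle X\rangle_I\le C_Mk^{0.46}$. From (2.12) and (2.19), $\langle Z\rangle_I\le C_Mk^{1.4}$. Hence, for large $n_1$, there is a time in $I$ at which both $X\le k^{0.47}$ and $Z\le k^2$. Since $t_--t_1\ge\ell/8$, (2.18) gives $\|P\|_\infty\le k^{N_1}$ on $I$. This proves $(\mathrm D_n)$.

*Step 4: Conclusion.* By downward induction, $(\mathrm D_{n_1})$ holds. Thus $X+Z+\|P\|_\infty\le C_2$ at some time $t_1\in[t-2,t-1]$, where $C_2$ depends only on $K$ and the equations.

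Let $\Lambda>C_2$. As long as $\|P\|_\infty\le\Lambda$, we have $\rho\le M:=C\Lambda^{1/\gamma_0}$. Since $N_0<\gamma_0$, we can fix $\Lambda$ so large that

$$C_2+C(MC_2^2)^{N_0}\le\Lambda/2 .$$

By (2.3), with $L=C_2$,

$$G\le4k\eta+Lk^{-1}+L^{5/3}k^{-4/3}.$$

Choose $k$ large and then $\eta$ small, so that Lemma 2.3 applies. Then (2.16) gives $\|P\|_\infty\le\Lambda/2$. By continuity, all these bounds hold on $[t_1,t]$, and (2.14)–(2.16) yield (2.17). ∎

## 3. Global dynamics of the system (NSF)

### 3.1. Convergence to the equilibrium

Let $\theta_g=\exp(\rho_\infty^{-1}\int\rho\log\theta)$ and $f=\log(\theta/\theta_g)$, so that $\int\rho f=0$. Conservation of energy reads

$$
\rho_\infty(\theta_\infty-\theta_g)=\frac12\int\rho|u|^2+\int\big(H(\rho)-H(\rho_\infty)\big)+\theta_g\int\rho(e^f-1-f).\tag{3.1}
$$

All three terms on the right are nonnegative, since $H''=P'/\rho\ge0$. Together with $\mathcal S\ge-K$, this gives $c\le\theta_g\le\theta_\infty\le C$. The entropy deficit

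$$
\mathcal H=\mathcal S(U_\infty)-\mathcal S(U)=R\int\rho\log\frac\rho{\rho_\infty}+\rho_\infty\log\frac{\theta_\infty}{\theta_g}\tag{3.2}
$$

satisfies $0\le\mathcal H\le C$ and $\mathcal H'=-D$.

**Proposition 3.1.** *Suppose that $\|\rho\|_\infty+\|P\|_\infty+Z\le C$ on $[t_1,t_2]$. Then on this interval $\mathcal H(t)\le Ce^{-c(t-t_1)}$, and*

$$
\|(F+p_\infty,\ \omega,\ \theta-\theta_\infty)\|_1^2\le C(D+\mathcal H).\tag{3.3}
$$

*Proof.* We have $\|\theta\|_6\le C$ and $\|f\|_6\le CD^{1/2}$. By the Korn, Sobolev and Hölder inequalities,

$$\|u\|_4+\|\nabla u\|_{12/7}\le C\|\theta\|_6^{1/2}D^{1/2}\le CD^{1/2}.$$

Moreover, $|\theta-\theta_g|\le|f|(\theta+\theta_g)$ and $e^f-1-f\le f^2(1+e^f)$. Hence

$$\|\theta-\theta_g\|_2^2+\int\rho(e^f-1-f)\le CD .$$

With $r=\rho-\rho_\infty$, (3.1) and (3.2) now give

$$
c\big(\|\sqrt\rho\,u\|_2^2+\|r\|_2^2+\theta_\infty-\theta_g\big)\le\mathcal H\le C(D+\|r\|_2^2).\tag{3.4}
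$$

These bounds imply (3.3).

Let $\varphi=\nabla\Delta^{-1}r$ and $\mathcal I=\int\rho u\cdot\varphi$, so that $|\mathcal I|\le C\mathcal H$. Then

$$
\mathcal I'=\int pr-\nu\int r\operatorname{div}u+\int\rho u\otimes u:\nabla\varphi-\int\rho u\cdot\nabla\Delta^{-1}\operatorname{div}(\rho u).
$$

Since $P$ is nondecreasing, the first term is at least $R\theta_g\|r\|_2^2-CD^{1/2}\|r\|_2$. The second is bounded in absolute value by

$$CD^{1/2}\|\sqrt\theta\,r\|_2\le CD^{1/2}(\|r\|_2+D^{1/2}).$$

The last two are bounded by $C\|u\|_4^2\le CD$. Thus $\mathcal I'\ge c\|r\|_2^2-CD$.

For small $\tau>0$, the functional $\mathcal H-\tau\mathcal I$ is comparable to $\mathcal H$. By (3.4), its derivative is at most $-c\mathcal H$. This proves the decay. ∎

### 3.2. Propagation of the $H^2$ regularity

Let $b=\log(\rho/\rho_\infty)$. The continuity equation becomes

$$
\dot b+\Gamma(b)=g,\qquad g=-\nu^{-1}\big(F+p_\infty+R\rho(\theta-\theta_\infty)\big),\tag{3.5}
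$$

where $\nu\Gamma(b)=R\theta_\infty\rho+P(\rho)-p_\infty$. Note that $\Gamma(0)=0$ and $\Gamma'(b)\ge c\rho$. Put

$$\zeta_0=\|(F+p_\infty,\ \omega,\ \theta-\theta_\infty)\|_\infty,\qquad\zeta=\zeta_0+\|b\|_\infty .$$

**Proposition 3.2.** *Suppose that $\rho+\rho^{-1}+P+X+Z\le\Lambda$ on $[t_0,T)$, that $\int_Jw^2\le\Lambda$ for every subinterval $J$ with $|J|\le1$, and that*

$$\|U(t_0)\|_{H^2}+\int_{t_0}^T(1+t-t_0)\,\zeta w\,dt\le\Lambda .$$

*Then, for all such $J$,*

$$\sup_{[t_0,T)}\|U\|_{H^2}+\int_J\|(u,\theta)\|_{H^3}^2\le C(\Lambda).$$

*Proof.* In this proof the constants depend on $\Lambda$. Let $y=e+\|\nabla^2b\|_2$. Applying $\nabla^2$ to (3.5) and testing with $\nabla^2b$, we get

$$
y'+cy\le C\big(1+\|\nabla u\|_\infty y+\|\nabla^2u\|_4\|\nabla b\|_4+\|\nabla b\|_4^2+\|\nabla^2g\|_2\big).
$$

We have $\zeta\le Cw$ by (2.10), and $\|\nabla b\|_4^2\le C\|b\|_\infty y$ by (5.1). Therefore

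$$\|\nabla^2(F,\omega)\|_2\le C\|\nabla(\rho\dot u)\|_2\le Cw(1+\|\nabla b\|_3)\le Cwy^{1/2}.$$

The product and composition estimates in $H^2\cap L^\infty$ then give

$$\|\nabla^2g\|_2\le C(wy^{1/2}+\zeta y),\qquad\|\nabla^3u\|_2\le Cwy .$$

Using (5.1) once more,

$$\|\nabla^2u\|_4\|\nabla b\|_4\le C\big(\|\nabla u\|_\infty y+\zeta wy\big).$$

Since $\|\operatorname{div}u\|_\infty+\|\omega\|_\infty\le C\zeta$, inequality (5.2) gives $\|\nabla u\|_\infty\le\tau+C_\tau\zeta w\log y$ for every $\tau>0$. Taking $\tau$ small, we arrive at

$$y'+cy\le C\zeta w\,y\log y+Cw^2 .$$

Gronwall's inequality for $\log y$ yields $\log y\le C(1+t-t_0)$. Hence $\int_{t_0}^T\zeta w\log y\le C$. A second application of Gronwall's inequality, now keeping the damping term, gives $y\le C$.

By the momentum equation, $\|u\|_{H^2}\le C$, and we have seen that $\|u\|_{H^3}\le Cw$. Finally, write

$$\theta_t-\frac\kappa\rho\Delta\theta=-u\cdot\nabla\theta-R\theta\operatorname{div}u+\frac Q\rho .$$

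The right-hand side has $H^1$ norm at most $Cw$. Apply $\nabla$, test with $-\nabla\Delta\theta$, and use $\|\nabla\rho\,\Delta\theta\|_2\le C\|\Delta\theta\|_3$. This gives

$$\frac d{dt}\|\Delta\theta\|_2^2+c\|\nabla\Delta\theta\|_2^2\le Cw^2,$$

and the bounds on $\theta$ follow from Poincaré's inequality. ∎

### 3.3. Proof of Theorem 1.1

For a stiff gas let $T=T^*$. For the ideal gas let $[0,T)$ be the largest subinterval of $[0,T^*)$ on which $\rho\le2K$. In both cases $T>T_*$, where $T_*$ is fixed below.

*Step 1: Universal bounds.* Choose $T_1$ such that $Ce^{-cT_1}\le\eta$, with the constants of Propositions 2.4 and 3.1. By (2.1), among the first $\lfloor C/\eta\rfloor+1$ consecutive intervals of length $T_1+2$ there is one on which $\int D\le\eta$. The two propositions show that $\mathcal H\le\eta$ at its right endpoint.

Since $\mathcal H'=-D$ and $\mathcal H\ge0$, all the later entropy production is at most $\eta$. So there is $T_0$, depending only on $K$ and the equations, such that

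$$
\text{(2.17) holds and}\quad\mathcal H(t)+\int_{t-1}^tD\le Ce^{-ct}\qquad\text{for }T_0\le t<T.\tag{3.6}
$$

*Step 2: Bounds for the density.* By (2.10), $\|(F,\omega,\theta)\|_{W^{1,6}}\le Cw$. Combining this with (3.3), (3.6) and $\|h\|_\infty\le C\|h\|_1^{1/7}\|h\|_{W^{1,6}}^{6/7}$, we get

$$\int_{t-1}^t\zeta_0^2\le Ce^{-ct}\qquad(T_0+1\le t<T).$$

Since $\Gamma(b)\ge cb$ for $b\ge0$, integrating (3.5) along particle paths gives $b\le Ce^{-ct}$. We fix $T_*\ge T_0+1$ so large that $\rho\le\frac32\rho_\infty\le\frac32K$ for $t\ge T_*$. In particular, $T=T^*$ in the ideal case too.

From now on, the constants $C',c'$ may also depend on $\min\rho(T_*)$ and $\|U(T_*)\|_{H^2}$. As $\Gamma(b)<0$ for $b<0$, (3.5) gives $b\ge-C'$ on $[T_*,T^*)$. Then $\Gamma'\ge c'$ on the range of $b$, and so $\|b(t)\|_\infty\le C'e^{-c't}$.

*Step 3: Conclusion.* Proposition 3.2 now applies, and gives $\|U\|_{H^2}\le C'$ on $[T_*,T^*)$. Moreover

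$$\rho\dot\theta-\kappa\Delta\theta=Q-R\rho\theta\operatorname{div}u\ge-C\rho^2\theta^2,$$

so by the maximum principle $1/\min\theta$ grows at most linearly in time. The bound on $P$ keeps $\rho$ away from $\rho_*$. By Lemma 5.1, $T^*=\infty$.

Part 2 of the theorem follows from (3.6). Since $\rho\ge c'$ and $\theta\le C'$, (3.1) and (3.4) give

$$\|U-U_\infty\|_2^2\le C'\mathcal H\le C'e^{-ct}.$$

Interpolation with the $H^2$ bound proves the decay in $H^s$. In particular $\theta\to\theta_\infty$ uniformly, so $\theta$ is bounded away from zero. ∎

## 4. Global-in-time stability for the system (NSF)

### 4.1. Long time existence of the perturbed solution

Let $\bar U$, $\Lambda$, $U_0$ and $d$ be as in Theorem 1.2.

**Proposition 4.1.** *Let $T<\infty$. If $d$ is small enough, then $U$ exists beyond $T$, and*

$$\sup_{[0,T]}\|U\|_{H^2}+\int_0^T\|(u,\theta)\|_{H^3}^2\le C,\qquad\sup_{[0,T]}\|U-\bar U\|_{H^{7/4}}\le Cd^{1/8},$$

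*where $C$ depends only on $\bar U$, $\Lambda$ and $T$.*

*Proof.* By interpolation, $\|U_0-\bar U(0)\|_{H^{7/4}}\le Cd^{1/8}$. Since $H^{7/4}\subset L^\infty$, the datum $U_0$ is admissible for small $d$.

Fix $\tau>0$ so small that, on $[0,T]$, the bound $\|U-\bar U\|_{H^{7/4}}\le\tau$ confines $(\rho,\theta)$ to a fixed compact subset of $(0,\rho_*)\times(0,\infty)$. As long as this bound holds, $X\le C$. Then (2.13) bounds $\int Y$, and finitely many applications of Proposition 2.3 bound $Z$ and $\int w^2$.

Since $\zeta\le Cw$ and $T$ is finite, Proposition 3.2 gives the first estimate. Lemma 5.2 and interpolation then give the second. If $Cd^{1/8}<\tau$, a continuity argument and Lemma 5.1 complete the proof. ∎

### 4.2. Proof of Theorem 1.2

Choose $K$ such that $\bar U(0)$ satisfies (1.2) with strict inequalities, and such that $\sup\bar\rho<K$ in the ideal case. Apply Proposition 4.1 with $T=T_*(K)$. For small $d$, the solution $U$ satisfies the hypotheses of Theorem 1.1, so it is global. The constants $C',c'$ of Section 3.3 are uniform in $U_0$.

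The equilibria of $U$ and $\bar U$ differ by at most $Cd$. Lemma 5.2 and the exponential decay of both solutions give

$$\|U(t)-\bar U(t)\|_2\le C\min\{e^{Ct}d,\ e^{-ct}+d\}.$$

Use the first bound for $t\le|\log d|/(C+c)$ and the second afterwards. This yields $\sup_t\|U-\bar U\|_2\le Cd^{c/(C+c)}$. Interpolation with the uniform $H^2$ bounds finishes the proof. ∎

## 5. Appendix

We use the classical local theory in $H^2$; see [17], of which the periodic case is the simplest.

**Lemma 5.1.** *An admissible datum generates a unique maximal solution with*

$$U\in C([0,T^*);H^2),\qquad(u,\theta)\in L^2_{\rm loc}([0,T^*);H^3),\qquad0<\rho<\rho_*,\qquad\theta>0 .$$

*If $T^*<\infty$, then either $\|U\|_{H^2}$ is unbounded on $[0,T^*)$, or the values of $(\rho,\theta)$ lie in no compact subset of $(0,\rho_*)\times(0,\infty)$.*

For such solutions $(\dot u,\dot\theta)\in C_tL^2\cap L^2_tH^1$, which justifies the energy identities above by the usual regularization.

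**Lemma 5.2.** *Let $U,\bar U$ be solutions whose $(\rho,\theta)$ components take values in a fixed compact subset of $(0,\rho_*)\times(0,\infty)$. Suppose that both are bounded in $H^2$, and that their $(u,\theta)$ components are bounded in $L^2(J;H^3)$ uniformly for $|J|\le1$. Then, with $C$ depending only on these bounds,*

$$\|(U-\bar U)(t)\|_2\le Ce^{Ct}\|(U-\bar U)(0)\|_2 .$$

*Proof.* Let $(r,v,\vartheta)=U-\bar U$ and $\bar D_t=\partial_t+\bar u\cdot\nabla$. Then

$$
\begin{aligned}
\dot r&=-r\operatorname{div}u-\operatorname{div}(\bar\rho v),\\
\rho\dot v-\operatorname{div}\mathbb S(v)&=-\nabla(p-\bar p)-r\bar D_t\bar u-\rho v\cdot\nabla\bar u,\\
\rho\dot\vartheta-\kappa\Delta\vartheta&=Q-\bar Q-R(\rho\theta\operatorname{div}u-\bar\rho\bar\theta\operatorname{div}\bar u)-r\bar D_t\bar\theta-\rho v\cdot\nabla\bar\theta .
\end{aligned}
$$

Test these equations with $r,v,\vartheta$. Estimate $\nabla\bar\rho$, $\bar D_t\bar u$ and $\bar D_t\bar\theta$ in $L^3$, and the gradients of $u,\bar u,\bar\theta$ in $L^\infty$. After absorbing $\|\nabla(v,\vartheta)\|_2^2$, the quantity $e(t)=\int(r^2+\rho|v|^2+\rho\vartheta^2)$ satisfies

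$$e'\le C\big(1+\|(u,\bar u,\bar\theta)\|_{H^3}^2\big)e .$$

Gronwall's inequality concludes the proof. ∎

We have also used the Gagliardo–Nirenberg inequality

$$
\|\nabla h\|_4^2\le C\|h\|_\infty\|\nabla^2h\|_2,\tag{5.1}
$$

and, for every $A\ge2$, the Beale–Kato–Majda type inequality

$$
\|\nabla u\|_\infty\le C\big(\|\operatorname{div}u\|_\infty+\|\operatorname{curl}u\|_\infty\big)\log A+CA^{-1/2}\|\nabla^3u\|_2 .\tag{5.2}
$$

To obtain (5.2), bound each dyadic block of frequency at most $A$ by the divergence and the curl, and apply Bernstein's inequality to the remaining blocks.
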